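\documentclass{amsart}

\usepackage{amsmath,amssymb,esint,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbf{R}}
\newcommand{\Sp}{\mathbf{S}^2}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\curl}{\operatorname{curl}}
\newcommand{\tr}{\operatorname{tr}}

\begin{document}

\title{Fractal defects of liquid crystals with variable degree of orientation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For every $d<3$ there is an open set of material constants for which the Ericksen energy is positive definite and every minimizer in a ball with radial boundary data has a defect set of Hausdorff dimension at least $d$. Hence the dimension estimates of the one-constant theory fail for general material constants.
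\end{abstract}

\maketitle

\section{Introduction}

\subsection{The Ericksen model and earlier works}

The molecules of a nematic liquid crystal are elongated and tend to line up with their neighbors. A uniaxial state of a sample $\Omega\subset\R^3$ is recorded by a unit vector field $n$, the preferred direction, and by a scalar $s$, which measures how closely the molecules follow that direction. The value $s=0$ means that they are disordered. If $s$ is frozen, the elastic energy density is that of Oseen and Frank:
\begin{equation*}
W(n)=\kappa_1(\dv n)^2+\kappa_2(n\cdot\curl n)^2+\kappa_3|n\times\curl n|^2+(\kappa_2+\kappa_4)\left[\tr(\nabla n)^2-(\dv n)^2\right].
\end{equation*}
Its minimizers are smooth outside a set of dimension less than one \cite{HKL}, so it cannot account for the lines and walls seen in experiments.

Ericksen \cite{Ericksen} let $s$ vary. His energy is the integral of a bulk potential $\psi(s)$ and of an elastic density with eight material constants:
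\begin{equation}\label{X}
X=s^2W(n)+\kappa_5|\nabla s|^2+\kappa_6(\nabla s\cdot n)^2+\kappa_7\,s(\nabla s\cdot n)\dv n+\kappa_8\,s\nabla s\cdot(\nabla n)n,
\end{equation}
cf. \cite{LinPoon}, \cite{LinWang}, \cite{Walker}. The density is \emph{positive definite} if, for some $\Lambda\geq1$,
\begin{equation}\label{elliptic}
\Lambda^{-1}\left(|\nabla s|^2+s^2|\nabla n|^2\right)\leq X\leq\Lambda\left(|\nabla s|^2+s^2|\nabla n|^2\right).
\end{equation}
The director may be singular where $s$ vanishes, and $\{s=0\}$ is called the \emph{defect set}. As in \cite{AHL}, we work with $s\geq0$.

Much is known about this set in the one-constant case $X=k|\nabla s|^2+s^2|\nabla n|^2$, where minimizers are harmonic maps into a cone. Lin \cite{Lin89}, \cite{Lin91} proved that the defect set of a nontrivial minimizer has Hausdorff dimension at most $2$, and at most $1$ if $k>1$. Walls do occur for small $k$ \cite{AmbrosioVirga}. For $k>1$, Hardt and Lin \cite{HardtLin93} showed that defects are isolated, and that lines appear once $n$ is identified with $-n$. In the latter model, Alper, Hardt and Lin \cite{AHL} proved that the defect set is locally made of finitely many points and H\"older curves. Alper \cite{Alper} showed that these curves have finite length.

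All of these results rest on the monotonicity of Almgren's frequency, for which no substitute is known outside the one-constant case. Lin and Poon \cite{LinPoon} studied the existence and regularity of minimizers for general constants. Whether the dimension estimates extend to general constants is recorded as an open problem in \cite[Section 1.2]{Alper}, where the density is written without the two coupling terms.

\subsection{The main result and an outline}

We show that for the density \eqref{X} the estimates do not extend, and that no bound below $3$ can replace them. Start from any positive definite $X$, for instance a one-constant density, and consider
\begin{equation}\label{XK}
X+K\left(s\dv n+m\nabla s\cdot n\right)^2,\qquad 0<m<1,\quad K>0.
\end{equation}
This is again a positive definite density of the form \eqref{X}, with $\kappa_1,\kappa_6,\kappa_7$ increased by $K,Km^2,2Km$. Our main result, Corollary \ref{main}, contains the following statement.

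\smallskip
\emph{Let $d<3$. If $m$ is close enough to $1$, and then $K$ is large enough, every minimizer of the integral of \eqref{XK} over the unit ball, with $s$ a positive constant and $n(x)=x$ on the boundary, has a defect set of Hausdorff dimension at least $d$.}
\smallskip

The defects we find are singular points of $n$, and $s$ does not vanish identically near any of them. The conclusion holds on an open set of material constants, in any smooth domain, and for any Lipschitz nonvanishing boundary data for which $s^mn$ has nonzero total flux.

Here is the mechanism. Where $s>0$, the new term is $Ks^{2-2m}(\dv s^mn)^2$. For large $K$, the flux of $s^mn$ that crosses the boundary is therefore expensive to absorb in $\{s>0\}$. It can instead be absorbed by the defect set, at a cost independent of $K$. We do this with a Cantor set of dimension greater than $2+m/(2-m)$, a number that tends to $3$ as $m\to1$. The main difficulty is that $K$ is finite. A minimizer might follow such a pattern for finitely many scales, spread the flux thinly, and then absorb it in $\{s>0\}$. We rule this out by showing that a ball which absorbs a definite amount of flux, relative to its energy, contains many smaller balls that do the same.

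Our examples use the coupling constant $\kappa_7$. We do not settle the case $\kappa_7=\kappa_8=0$. We show in Proposition \ref{plap} that a dimension estimate in that case would imply unique continuation for $p$-harmonic functions in $\R^3$. We also do not treat the projective model, or potentials that blow up at $s=1$. We allow $\psi\equiv0$, which is the case analyzed in \cite{AHL}, and potentials of quadratic growth. The continuity of $s$ is neither used nor proved.

Several tools are classical. Our extension operator averages radial projections, in the manner of Federer and Fleming \cite{FF} and Bogovski\u{\i} \cite{Bogovskii}. The energy inequality derived from it is of hole-filling type \cite{Widman}. The Cantor sinks are related to nonremovable sets for the divergence equation \cite{Ponce}, and the refinement through scales recalls domain branching in ferromagnets \cite{CKO}.

Section \ref{Prelim} introduces the flux and its elementary estimates. In Section \ref{Sinks} we construct comparison maps on which the $K$-term vanishes. In Section \ref{Charged} we study the balls that absorb flux and those that do not. The main result is proved in Section \ref{Size}.

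\section{Preliminaries}\label{Prelim}

We fix $\Lambda\geq1$. Throughout, $m\in[\frac12,1)$, $q=1/m\in(1,2]$ and $K\geq1$. Constants denoted by $C$ depend at most on $\Lambda$ unless we say otherwise; in particular they do not depend on $m$ or $K$. For a ball $B$ of radius $r=r(B)$, we write $tB$ for the concentric ball of radius $tr$.

Configurations are maps $u=sn\in H^1(\Omega;\R^3)$. Thus $s=|u|$, and where $u\neq0$ we have $n=u/|u|$ and $s\nabla n=\nabla u-n\otimes\nabla s$. Almost everywhere on $\{u=0\}$ we have $\nabla u=0$, and all elastic densities are given the value zero there. Then $|\nabla u|^2=|\nabla s|^2+s^2|\nabla n|^2$. We set
\begin{equation*}
D(u)=s\dv n+m\nabla s\cdot n=\dv u-(1-m)\,n\cdot\nabla s,\qquad e(u)=|\nabla u|^2+KD(u)^2.
\end{equation*}

\begin{definition}\label{defmin}
Let $X$ satisfy \eqref{X} and \eqref{elliptic}. Let $\psi:[0,\infty)\to\R$ be continuous and bounded below, with $|\psi(s)-\psi(0)|\leq\Lambda s^2$. A \emph{minimizer} in a bounded smooth domain $\Omega$ is a map that minimizes
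\begin{equation*}
\int_\Omega\left[X(u)+KD(u)^2+\psi(|u|)\right]\mathrm{d}x
\end{equation*}
among maps in $H^1(\Omega;\R^3)$ with the same trace. Its \emph{defect set} is
\begin{equation*}
\mathcal{Z}(u)=\Big\{x\in\Omega\,:\,\lim_{t\downarrow0}\fint_{B_t(x)}s=0\Big\}.
\end{equation*}
\end{definition}

If $s$ is continuous, then $\mathcal{Z}(u)=s^{-1}\{0\}$.

\begin{lemma}\label{exist}
Minimizers exist for all boundary data in $H^{1/2}(\partial\Omega;\R^3)$. If $u$ is a minimizer and $B\subset\Omega$ is a ball of radius $r\leq1$, then
\begin{equation}\label{quasi}
\int_Be(u)\leq\Lambda^2\int_B\left(|\nabla w|^2+r^{-2}|w|^2+r^{-2}|u|^2\right)
\end{equation}
for every $w\in H^1(B;\R^3)$ with $w=u$ on $\partial B$ and $D(w)=0$ almost everywhere.
\end{lemma}

\begin{proof}
The elastic density equals $g(u,\nabla u)$, where $g(0,\cdot)=0$ and $g(y,\cdot)$ is a nonnegative quadratic form depending continuously on $y\neq0$. So $g$ is nonnegative, lower semicontinuous, and convex in its second argument. Its integral is therefore weakly lower semicontinuous on $H^1$ \cite{Ioffe}. Existence follows from \eqref{elliptic} and Fatou's lemma. For \eqref{quasi}, compare $u$ with $w$ and use $e(u)\leq\Lambda(X(u)+KD(u)^2)$.
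\end{proof}

This is all we shall use of minimality, apart from one global energy bound. We say that $u\in H^1(B_0;\R^3)$ is of \emph{class $\mathcal{M}(m,K)$} on a ball $B_0$ if \eqref{quasi} holds for all balls $B\subset B_0$ and all such $w$. The class is preserved by translations and dilations of the domain, and by multiplication of $u$ by positive constants.

The field whose flux we follow is
\begin{equation*}
J=J(u)=|u|^{m-1}u=s^mn,\qquad u=|J|^{q-1}J.
\end{equation*}
For $y,y'\in\R^3$, taking the scalar product of $|y|^{q-1}y-|y'|^{q-1}y'$ with $y-y'$ shows that
\begin{equation}\label{power}
(|y|+|y'|)^{q-1}|y-y'|\leq2\left||y|^{q-1}y-|y'|^{q-1}y'\right|.
\end{equation}
In particular $|J(u)-J(v)|\leq2|u-v|^m$. If $\chi$ is a bounded Lipschitz function that vanishes near $0$ and is constant near infinity, the chain rule gives
\begin{equation}\label{chain}
\dv(\chi(s)J)=\chi(s)s^{m-1}D(u)+\chi'(s)s^m\,n\cdot\nabla s.
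\end{equation}
Likewise, if $G$ is a vector field of class $W^{1,4}$ on a smooth bounded domain, then $w=|G|^{q-1}G$ is in $H^1$, and
\begin{equation}\label{fromG}
|\nabla w|\leq2|G|^{q-1}|\nabla G|,\qquad D(w)=|G|^{q-1}\dv G.
\end{equation}

To a ball $B$ of radius $r$ we attach four quantities:
\begin{align*}
E(B)&=\frac1r\int_Be(u),\qquad a(B)=\fint_Bs,\\
F(B)&=\sup\Big\{\int J\cdot\nabla\varphi\,:\,\varphi\text{ Lipschitz},\ \varphi=0\text{ outside }B,\ |\nabla\varphi|\leq1/r\Big\},\\
\Psi(B)&=r^2E(B)\left(E(B)+a(B)^2\right)^{m/2-1},
\end{align*}
with $\Psi(B)=0$ if $E(B)=0$. The number $F(B)$ measures the flux absorbed or emitted in $B$. It depends continuously on $u\in L^2(B)$, and
\begin{equation}\label{mono}
F(B')\leq\frac{r(B)}{r(B')}F(B)\qquad\text{if }B'\subset B.
\end{equation}
The three quantities $F(B)$, $\Psi(B)$ and $r^2E(B)^{m/2}$ scale in the same way. So when comparing them we may assume that $B=B_1(0)$ and $E(B)=1$, provided $E(B)>0$. Note also that
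\begin{equation}\label{Psibounds}
\Psi(B)\leq r^2E(B)^{m/2},\qquad\Psi(B)\leq r^2E(B)\,a(B)^{m-2}.
\end{equation}

\begin{lemma}\label{fluxlemma}
For every $u\in H^1(B;\R^3)$,
\begin{align}
F(B)&\leq Cr^2E(B)^{m/2},\label{flux1}\\
F(B)&\leq C\Psi(B)+CK^{-1/2}r^2E(B)^{m/2}.\label{flux2}
\end{align}
\end{lemma}

\begin{proof}
Let $r=1$ and write $E=E(B)$, $a=a(B)$. Let $\varphi$ be admissible, so that $|\varphi|\leq1$. With $\bar u$ the mean of $u$,
\begin{equation*}
\int J\cdot\nabla\varphi=\int\left(J(u)-J(\bar u)\right)\cdot\nabla\varphi\leq2\int_B|u-\bar u|^m\leq CE^{m/2}.
\end{equation*}
This proves \eqref{flux1}, and also \eqref{flux2} when $a^2\leq E$.

Suppose that $a^2>E$. Let $\chi=0$ on $[0,a/4]$, $\chi=1$ on $[a/2,\infty)$, and let $\chi$ be affine in between. By the Poincar\'e inequality, $N=B\cap\{s\leq a/2\}$ has measure at most $CE/a^2$. By \eqref{chain},
\begin{align*}
\int J\cdot\nabla\varphi&=\int(1-\chi(s))J\cdot\nabla\varphi-\int\varphi\dv(\chi(s)J)\\
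&\leq a^m|N|+Ca^{m-1}\int_N|\nabla s|+Ca^{m-1}\int_B|D(u)|\\
&\leq Ca^{m-2}E+CK^{-1/2}a^{m-1}E^{1/2}.
\end{align*}
Finally, $a^{m-2}E\leq2\Psi(B)$ and $a^{m-1}E^{1/2}\leq E^{m/2}$.
\end{proof}

\begin{lemma}\label{cover}
There is an absolute constant $C_*\geq2$ with the following property. If $0<t\leq r(B)$ and $\{x_i\}$ is a maximal $t/2$-separated subset of $B$, then
\begin{equation*}
F(B)\leq C_*\sum_iF(B_t(x_i)),
\end{equation*}
and no point lies in more than $C_*$ of the closed balls $\overline{B_{4t}(x_i)}$.
\end{lemma}

\begin{proof}
The overlap bound follows by comparing volumes. Put $\eta_i=(1-|x-x_i|/t)_+$ and $\chi_i=\eta_i/\max\{\sum_j\eta_j,\frac12\}$. Then $\sum_i\chi_i=1$ on $B$. If $\varphi$ is admissible for $B$, then $\varphi\chi_i$ vanishes outside $B_t(x_i)$ and $|\nabla(\varphi\chi_i)|\leq C/t$.
\end{proof}

For each $\theta\in(0,\frac18]$, fix a maximal $\theta/8$-separated subset of $B_{1/4}(0)$. Let $\mathcal{S}_\theta(B_1(0))$ be the family of balls of radius $\theta$ centered at its points. Define $\mathcal{S}_\theta(B)$ for other balls by translation and dilation. The members of $\mathcal{S}_\theta(B)$ lie in $\frac38B$, their closures overlap at most $C_*$ times, and
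\begin{equation}\label{subadd}
F(\tfrac14B)\leq C_*\sum_{B'\in\mathcal{S}_\theta(B)}F(\tfrac14B').
\end{equation}

We shall use two standard facts on the divergence equation, cf. \cite{Bogovskii}, \cite[Section III.3]{Galdi}. If $O$ is a bounded connected Lipschitz domain and $h\in L^4(O)$ has mean zero, then $h=\dv V$ for some $V\in W^{1,4}_0(O;\R^3)$ with $\|V\|_{W^{1,4}}\leq C(O)\|h\|_{L^4}$. If $O$ is a connected open set and $h\in C_c^\infty(O)$ has integral zero, then $h=\dv V$ for some $V\in C_c^\infty(O;\R^3)$.

\section{Sinks and Comparison Maps}\label{Sinks}

In this section $B_\rho=B_\rho(0)$ and $A=\{\frac12<|x|<\frac34\}$. We fix $\beta\in C_c^\infty(A)$ with $\int\beta=1$. We first show that flux can be hidden in the defect set at finite cost. This is where the condition $m<1$ is essential.

\begin{lemma}\label{sink}
For every $m\in[\frac12,1)$ there are a compact null set $S\subset B_{1/2}$ and a vector field $Y$, smooth in $\R^3\setminus S$ and compactly supported in $B_{3/4}$, such that
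\begin{equation*}
\dv Y=-\beta\ \text{ in }\R^3\setminus S,\qquad|Y|^{q-1}Y\in H^1(\R^3;\R^3).
\end{equation*}
\end{lemma}

\begin{proof}
Since $q>1$, we can choose $\lambda<\frac12$ so close to $\frac12$ that
\begin{equation}\label{lambda}
8\lambda\,(8\lambda^2)^{-2q}<1.
\end{equation}
Let $U=(-\frac14,\frac14)^3$ and $T_i(x)=\lambda x+p_i$, where $p_1,\dots,p_8$ are the points of $\{\pm\frac18\}^3$. The cubes $T_i(\overline U)$ are disjoint and lie in $U$. For a word $I=i_1\dots i_j$ of length $|I|=j\geq0$, put $T_I=T_{i_1}\circ\dots\circ T_{i_j}$. Set
\begin{equation*}
U_j=\bigcup_{|I|=j}T_I(U),\qquad S=\bigcap_j\overline{U_j}.
\end{equation*}
Then $|U_j|=(8\lambda^3)^j|U|$. The set $S$ is a product of three Cantor sets, so $U\setminus S$ and $B_{3/4}\setminus S$ are connected.

Choose $\beta_0\in C_c^\infty(U\setminus S)$ with integral one, and let $\beta_I=\lambda^{-3|I|}\beta_0\circ T_I^{-1}$. There are $V\in C_c^\infty(U\setminus S;\R^3)$ and $V'\in C_c^\infty(B_{3/4}\setminus S;\R^3)$ with
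\begin{equation*}
\dv V=\frac18\sum_{i=1}^8\beta_i-\beta_0,\qquad\dv V'=\beta_0-\beta.
\end{equation*}
Define
\begin{equation*}
Y=V'+\sum_IV_I,\qquad V_I=(8\lambda^2)^{-|I|}\,V\circ T_I^{-1}.
\end{equation*}
The sum is locally finite outside $S$. Since $\dv V_I=8^{-|I|}(\frac18\sum_i\beta_{Ii}-\beta_I)$, its divergence telescopes, and $\dv Y=-\beta$ outside $S$.

There is an integer $l$ such that $V$ and $V'$ vanish on $U_l$. Then $V_I$ is supported in $T_I(U)\setminus U_{|I|+l}$. So at a point of $U_j\setminus U_{j+1}$, with $j\geq l$, at most $l$ terms are nonzero, and they have $j-l<|I|\leq j$. Hence, with constants depending on $m$,
\begin{equation*}
|Y|\leq C(8\lambda^2)^{-j},\qquad|\nabla Y|\leq C\lambda^{-j}(8\lambda^2)^{-j}\qquad\text{on }U_j\setminus U_{j+1}.
\end{equation*}
Therefore
\begin{equation*}
\int_{U_j\setminus U_{j+1}}|Y|^{2q-2}|\nabla Y|^2\leq C\left[8\lambda(8\lambda^2)^{-2q}\right]^j,
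\end{equation*}
which is summable by \eqref{lambda}. The partial sums $Y_j$ of the series are smooth and satisfy the same bounds. By \eqref{fromG}, the maps $|Y_j|^{q-1}Y_j$ are bounded in $H^1_0(B_{3/4})$. They converge to $|Y|^{q-1}Y$ outside $S$, so this map is in $H^1$.
\end{proof}

Next we extend arbitrary boundary data so that $D$ vanishes. It will be important that only the cost of the net flux depends on $m$.

\begin{lemma}\label{extension}
Let $g\in H^{1/2}(\Sp;\R^3)$ and $\Phi=\int_{\Sp}J(g(z))\cdot z\,\mathrm{d}A(z)$. There is $w\in H^1(B_1;\R^3)$ with trace $g$ such that $D(w)=0$ almost everywhere and
\begin{equation*}
\|w\|_{H^1(B_1)}^2\leq C\|g\|_{H^{1/2}(\Sp)}^2+C(m)|\Phi|^{2q}.
\end{equation*}
\end{lemma}

\begin{proof}
We begin with a linear operator. Fix $\omega\in C_c^\infty(B_{1/4})$ with $\int\omega=1$. For $y\in B_{1/4}$ and $x\neq y$, let $z=z(x,y)$ be the point where the ray from $y$ through $x$ meets $\Sp$. For smooth $f:\Sp\to\R^3$ and $|x|>\frac14$, put
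\begin{equation*}
Rf(x)=\int\left(f(z)\cdot\nabla\omega(y)\right)|z-y|^3\,\frac{x-y}{|x-y|^3}\,\mathrm{d}y.
\end{equation*}
This field is smooth for $|x|>\frac14$. For fixed $y$, the integrand is $(x-y)/|x-y|^3$ times a function of the direction of $x-y$. Hence $\dv Rf=0$. If $|x|=1$, then $z=x$, and integration by parts gives
\begin{equation*}
Rf(x)=\int\left(f(x)\cdot\nabla\omega(y)\right)(x-y)\,\mathrm{d}y=f(x).
\end{equation*}

For $\frac14<|x|<1$, substitute $y=z+\tau(x-z)$ with $z\in\Sp$ and $\tau>1$. Then $\mathrm{d}y=(\tau-1)^2(1-x\cdot z)\,\mathrm{d}\tau\,\mathrm{d}A(z)$, and we obtain $Rf(x)=\int_{\Sp}P(x,z)f(z)\,\mathrm{d}A(z)$ with
\begin{equation*}
P(x,z)=(1-x\cdot z)\,(z-x)\otimes\int_1^\infty\nabla\omega(z+\tau(x-z))\,\tau^3\,\mathrm{d}\tau.
\end{equation*}
Write $\delta=1-|x|$. If $z+\tau(x-z)\in B_{1/4}$, then $\frac{3}{4\tau}\leq\delta\leq|x-z|\leq\frac{5}{4\tau}$. So $P(x,\cdot)$ is supported in the cap $\Gamma(x)=\{z\in\Sp:|z-x|\leq2\delta\}$, whose area is comparable to $\delta^2$, and
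\begin{equation*}
|P|\leq C\delta^{-2},\qquad|\nabla_xP|\leq C\delta^{-3}.
\end{equation*}
The kernel defines $Rf$ for all $f\in L^1(\Sp)$. By approximation, $Rf$ is smooth and divergence free for $\frac14<|x|<1$, and its flux through each sphere $\partial B_\rho$ in this range is $\int_{\Sp}f\cdot z$.

For a constant vector $c$, the field $Rc$ is smooth up to $\Sp$ and equals $c$ there. Thus $|Rc-c|\leq C\delta|c|$ and $|\nabla Rc|\leq C|c|$ for $\frac12\leq|x|<1$. Writing $Rf=R(f-c)+Rc$, we draw two conclusions. First, $Rf$ has radial limit $f(z)$ at every Lebesgue point $z$ of $f$. Second, for $\frac12\leq|x|<1$,
\begin{equation}\label{Rbounds}
|Rf(x)|\leq CM,\qquad|\nabla Rf(x)|\leq\frac C\delta\fint_{\Gamma(x)}o(z)\,\mathrm{d}A(z)+CM,
\end{equation}
where $M=\fint_{\Gamma(x)}|f|$ and $o(z)=\fint_{\Gamma(x)}|f(z')-f(z)|\,\mathrm{d}A(z')$.

Now take $f=J(g)$ and $w_0=|Rf|^{q-1}Rf$. Since $M\leq|f(z)|+o(z)$, Jensen's inequality and \eqref{power} give
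\begin{equation*}
M^{q-1}o(z)\leq|f(z)|^{q-1}o(z)+o(z)^q\leq C\fint_{\Gamma(x)}|g(z')-g(z)|\,\mathrm{d}A(z').
\end{equation*}
Also $M^q\leq\fint_{\Gamma(x)}|g|$. By \eqref{fromG} and \eqref{Rbounds},
\begin{equation*}
|w_0(x)|^2+|\nabla w_0(x)|^2\leq\frac{C}{\delta^6}\int_{\Gamma(x)}\int_{\Gamma(x)}|g(z)-g(z')|^2+\frac{C}{\delta^2}\int_{\Gamma(x)}|g|^2.
\end{equation*}
If $z,z'\in\Gamma(x)$, then $\delta\geq|z-z'|/4$. For given $\delta$, the points $x$ with $z\in\Gamma(x)$ fill an area of at most $C\delta^2$ on $\partial B_{1-\delta}$. Integrating in $x$, we get
\begin{equation*}
\|w_0\|_{H^1(B_1\setminus B_{1/2})}^2\leq C\int_{\Sp}\int_{\Sp}\frac{|g(z)-g(z')|^2}{|z-z'|^3}+C\int_{\Sp}|g|^2\leq C\|g\|_{H^{1/2}}^2.
\end{equation*}
The radial limits of $w_0$ show that its trace on $\Sp$ is $g$.

It remains to fill in the center. Let $\zeta$ be smooth and radial, with $\zeta=0$ near $\overline{B_{1/2}}$ and $\zeta=1$ near $\R^3\setminus B_{3/4}$. The function $h=\nabla\zeta\cdot Rf-\Phi\beta$ is supported in $A$, has integral zero, and is bounded by $C\|f\|_{L^1}$. Choose $V\in W^{1,4}_0(A;\R^3)$ with $\dv V=-h$ and $\|V\|_{W^{1,4}}\leq C\|f\|_{L^1}$, and extend it by zero. With $Y$ from Lemma \ref{sink}, put
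\begin{equation*}
G=\zeta Rf+\Phi Y+V,\qquad w=|G|^{q-1}G.
\end{equation*}
The field $G$ is locally of class $W^{1,4}$ and divergence free in $B_1\setminus S$. So $D(w)=0$ almost everywhere by \eqref{fromG}. We have $w=w_0$ outside $B_{3/4}$, and $w=|\Phi|^{q-1}\Phi\,|Y|^{q-1}Y$ in $B_{1/2}$. In $A$,
\begin{equation*}
\|w\|_{H^1(A)}^2\leq C\|G\|_{W^{1,4}(A)}^{2q}\leq C\|f\|_{L^1}^{2q}+C(m)|\Phi|^{2q}.
\end{equation*}
Since $\|f\|_{L^1}^{2q}\leq C\|g\|_{L^2}^2$, the lemma follows.
\end{proof}

The extension yields a Caccioppoli-type inequality whose constants do not involve $K$.

\begin{lemma}\label{cacc}
There are constants $C=C(\Lambda)$ and $C_m=C(m,\Lambda)$ such that, if $u$ is of class $\mathcal{M}(m,K)$ on a ball $B$ of radius $r$, then
\begin{equation*}
\int_{\frac12B}e(u)\leq\frac1{16}\int_Be(u)+\frac{C}{r^2}\int_B|u|^2+C_m\,r^{1-4q}F(B)^{2q}.
\end{equation*}
\end{lemma}

\begin{proof}
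By scaling, let $B=B_1$. Let $N$ be a positive integer and $h=1/(4N)$. Divide $B_1\setminus B_{1/2}$ into $N$ shells of width $2h$. One of them, $\{t<|x|<t+2h\}$, carries at most $N^{-1}\int_Be(u)$ of the energy.

The flux $\Phi(\rho)$ of $J$ through $\partial B_\rho$ is continuous in $\rho$, because the traces $u(\rho\,\cdot)$ are continuous in $L^2(\Sp)$. The test function $\varphi=\min\{h,(t+2h-|x|)_+\}$ shows that
\begin{equation*}
\Big|\int_{t+h}^{t+2h}\Phi(\rho)\,\mathrm{d}\rho\Big|\leq F(B).
\end{equation*}
By the mean value theorem, $|\Phi(\rho)|\leq F(B)/h$ for some $\rho\in(t+h,t+2h)$.

Apply the trace inequality in $B_\rho$ to the product of $u$ with a cutoff that equals $1$ on $\partial B_\rho$ and vanishes on $B_{\rho-h}$. This gives
\begin{equation*}
\|u\|_{H^{1/2}(\partial B_\rho)}^2\leq\frac CN\int_Be(u)+CN^2\int_B|u|^2.
\end{equation*}
Now use the extension of Lemma \ref{extension}, rescaled to $B_\rho$, in \eqref{quasi}:
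\begin{equation*}
\int_{B_\rho}e(u)\leq\frac CN\int_Be(u)+CN^2\int_B|u|^2+C(m,\Lambda)\left(NF(B)\right)^{2q}.
\end{equation*}
Choose $N=N(\Lambda)$ so that $C/N\leq1/16$.
\end{proof}

\section{Charged and Uncharged Balls}\label{Charged}

With $C_m$ as in Lemma \ref{cacc}, we fix for each $m$ a number $\sigma_m>0$ such that
\begin{equation}\label{sigmam}
C_m\sigma_m^{2q}\leq1-m.
\end{equation}

\begin{definition}
Let $\sigma>0$. A ball $B$ of radius $r$ is \emph{$\sigma$-charged} for $u$ if
\begin{equation*}
F(\tfrac12B)\geq\sigma r^2E(B)^{m/2}>0.
\end{equation*}
It is \emph{charged} if it is $\sigma_m$-charged, and \emph{uncharged} otherwise.
\end{definition}

We first show that charged balls look like neighborhoods of defects: $s$ is controlled by the energy, and $n$ is far from constant.

\begin{lemma}\label{shape}
There are $K_1$ and $c>0$, depending only on $m$ and $\Lambda$, such that for $K\geq K_1$ every charged ball $B$ satisfies
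\begin{equation*}
c\,a(B)^2\leq E(B),\qquad\int_Bs^2|n-\xi|^2\geq c\int_Bs^2>0\quad\text{for all }\xi\in\Sp.
\end{equation*}
\end{lemma}

\begin{proof}
Normalize $B=B_1(0)$ and $E(B)=1$. By \eqref{mono} and \eqref{flux2},
\begin{equation*}
\sigma_m\leq C\left(1+a(B)^2\right)^{m/2-1}+CK^{-1/2}.
\end{equation*}
For large $K$ this bounds $a(B)$, which is the first claim.

If the second claim fails, there are $K_i\to\infty$, normalized maps $u_i$ for which $B$ is charged, and $\xi_i\in\Sp$ with $\|u_i-s_i\xi_i\|_{L^2(B)}\to0$. The maps $u_i$ are bounded in $H^1(B)$. Along a subsequence they converge weakly in $H^1$ and strongly in $L^2$ to a map $u=s\xi$, with $\xi\in\Sp$ constant. In the sense of distributions,
\begin{equation*}
s_iD(u_i)=s_i\dv u_i-(1-m)\,u_i\cdot\nabla s_i\ \longrightarrow\ m\,s\,\partial_\xi s.
\end{equation*}
The left side tends to zero in $L^1$, since $\|D(u_i)\|_{L^2}\leq K_i^{-1/2}$. So $s$ is constant in the direction $\xi$, and $J(u)=s^m\xi$ is divergence free. Then $F(\frac12B)=0$ for $u$. This contradicts the continuity of $F$, as $F(\frac12B)\geq\sigma_m$ for each $u_i$.
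\end{proof}

The next lemma says that $\Psi$ decays when an uncharged ball is subdivided. By \eqref{flux2}, this will prevent the flux from being spread over such balls.

\begin{lemma}\label{decay}
For every $\epsilon\in(0,\frac18]$ there are $\theta_0>0$ and $m_0<1$, depending only on $\epsilon$ and $\Lambda$, with the following property. Let $m\in(m_0,1)$ and $K\geq1$. If $u$ is of class $\mathcal{M}(m,K)$ on an uncharged ball $B$, then for some $\theta\in[\theta_0,\epsilon]$,
\begin{equation}\label{decayineq}
\sum_{B'\in\mathcal{S}_\theta(B)}\Psi(B')\leq\epsilon\,\Psi(B).
\end{equation}
\end{lemma}

\begin{proof}
Suppose not. Then there are $m_i\to1$, $K_i\geq1$, and maps $u_i$ of class $\mathcal{M}(m_i,K_i)$ on $B=B_1(0)$, for which $B$ is uncharged and \eqref{decayineq} fails for all $\theta\in[1/i,\epsilon]$. We mark the quantities of $u_i$ with the index $i$. Necessarily $E_i(B)>0$, so we may assume that $E_i(B)=1$. Then $F_i(\frac12B)<\sigma_{m_i}$. With $b_i=\max\{1,a_i(B)\}$, we have
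\begin{equation}\label{Psilower}
\Psi_i(B)\geq\tfrac12b_i^{m_i-2}.
\end{equation}

Call $B'\in\mathcal{S}_\theta(B)$ \emph{high} for $u_i$ if $a_i(B')\geq\theta^{1/2}b_i$, and \emph{low} otherwise. By \eqref{Psibounds} and \eqref{Psilower},
\begin{equation}\label{high}
\sum_{B'\text{ high}}\Psi_i(B')\leq\theta^{m_i/2}\,b_i^{m_i-2}\sum_{B'}\int_{B'}e(u_i)\leq2C_*\theta^{1/4}\,\Psi_i(B).
\end{equation}
By the Poincar\'e inequality, $|a_i(B')-a_i(B)|\leq C\theta^{-3}$. If $b_i\to\infty$ along a subsequence, then for fixed $\theta$ all the balls are eventually high. In that case \eqref{high} gives a contradiction for small $\theta$.

We may therefore assume that $b_i\to b<\infty$, that $u_i\to u$ weakly in $H^1(B)$ and strongly in $L^2(B)$, and that $e(u_i)\,\mathrm{d}x$ converges weakly to a measure $\mu$ on $B$ with $\mu(B)\leq1$. We claim that
\begin{equation}\label{density}
\lim_{t\downarrow0}t^{-3}\mu\big(\overline{B_t(x)}\big)=0\qquad\text{for almost every }x\in\tfrac38B\cap\{u=0\}.
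\end{equation}
Let $x\in\frac38B$ and $t<\frac18$. By \eqref{mono}, $F_i(B_t(x))\leq\sigma_{m_i}/(2t)$. By \eqref{sigmam}, the last term in Lemma \ref{cacc}, applied to $u_i$ on $B_t(x)$, tends to zero as $i\to\infty$. Hence
\begin{equation}\label{limitcacc}
\mu(B_{t/2}(x))\leq\frac1{16}\,\mu\big(\overline{B_t(x)}\big)+\frac{C}{t^2}\int_{B_t(x)}|u|^2.
\end{equation}
At almost every $x$, the measure $\mu$ has a finite density $\gamma(x)$ with respect to Lebesgue measure. At almost every point of $\{u=0\}$ we have $\nabla u(x)=0$, and therefore $\fint_{B_t(x)}|u|^2=o(t^2)$ by the $L^2$-differentiability of Sobolev functions; see \cite[Sections 1.6 and 6.1]{EG}. Dividing \eqref{limitcacc} by $|B_t|$ and letting $t\downarrow0$ gives $\gamma(x)/8\leq\gamma(x)/16$. This proves \eqref{density}.

Let $\mathcal{L}_\theta$ consist of the balls $B'\in\mathcal{S}_\theta(B)$ with $\fint_{B'}|u|\leq\theta^{1/2}b$. For fixed $\theta$ and large $i$, it contains every ball that is low for $u_i$. Put
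\begin{equation*}
H_\theta=\sum_{B'\in\mathcal{L}_\theta}\Big(\frac{\mu(\overline{B'})}{|B'|}\Big)^{1/2}\mathbf{1}_{B'}.
\end{equation*}
By \eqref{Psibounds}, and because $m_i\to1$,
\begin{equation}\label{low}
\limsup_{i\to\infty}\sum_{B'\text{ low}}\Psi_i(B')\leq\theta^{3/2}\sum_{B'\in\mathcal{L}_\theta}\mu(\overline{B'})^{1/2}\leq\int H_\theta.
\end{equation}
Bounded overlap gives $\int H_\theta^2\leq C_*^2$. Moreover $H_\theta\to0$ almost everywhere as $\theta\to0$. Indeed, a Lebesgue point of $u$ at which $u\neq0$ lies in no ball of $\mathcal{L}_\theta$ once $\theta$ is small, and on $\{u=0\}$ we can use \eqref{density}. It follows that $\int H_\theta\to0$.

Fix $\theta\leq\epsilon$ with $2C_*\theta^{1/4}<\epsilon/2$ and $\int H_\theta<\epsilon/(4b)$. By \eqref{Psilower}, \eqref{high} and \eqref{low}, the inequality \eqref{decayineq} holds for $u_i$ when $i$ is large. This is a contradiction.
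\end{proof}

We can now prove that charged balls reproduce themselves.

\begin{proposition}\label{many}
For every $d'\in(2,3)$ there is $m_0=m_0(d',\Lambda)<1$ with the following property. Given $m\in(m_0,1)$, $\sigma>0$ and an integer $j_0$, there are $K_2$ and an integer $j_1\geq j_0$ such that, if $K\geq K_2$ and $u$ is of class $\mathcal{M}(m,K)$ on a $\sigma$-charged ball $B$ of radius $r$, then for some integer $j\in[j_0,j_1]$ the ball $\frac34B$ contains at least $2^{jd'}$ disjoint charged balls with radii in $(2^{-j-1}r,2^{-j}r]$.
\end{proposition}

\begin{proof}
Put $\eta=(3-d')/8$. Choose $\epsilon\in(0,\frac18]$ such that
\begin{equation*}
C_*\epsilon\leq\tfrac12,\qquad C_*\leq\epsilon^{-\eta}.
\end{equation*}
Take $\theta_0$ and $m_0$ from Lemma \ref{decay}, increasing $m_0$ so that $1-m_0\leq\eta$. Normalize $B=B_1(0)$ and $E(B)=1$. Let $j_*\geq\max\{j_0,3\}$ and $L\geq1$ be integers to be chosen, and set $\theta_*=2^{-j_*}$.

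We build a finite tree of balls, always counted with multiplicity. Generation $0$ consists of the balls of radius $\theta_*$ centered at a maximal $\theta_*/8$-separated subset of $\frac12B$. They lie in $\frac34B$. An uncharged ball $B'$ of generation $k<L$ has as children the members of $\mathcal{S}_\theta(B')$, with $\theta$ given by Lemma \ref{decay}. Charged balls, and balls of generation $L$, have no children; we call them terminal.

Balls of generation $k$ have radii in $[\theta_*\theta_0^k,\theta_*\epsilon^k]$. Since children lie inside their parent, these balls overlap at most $C_*^{k+1}$ times. Lemma \ref{cover}, \eqref{subadd} and \eqref{mono} give
\begin{equation}\label{tree}
\sigma\leq F(\tfrac12B)\leq4\sum_{B'\text{ terminal}}C_*^{k(B')+1}F(B'),
\end{equation}
where $k(B')$ is the generation of $B'$.

Consider first the uncharged terminal balls, which belong to generation $L$. By \eqref{decayineq}, the sum of $\Psi$ over generation $L$ is at most $\epsilon^L$ times the sum over generation $0$. The latter is bounded in terms of $\theta_*$ by \eqref{Psibounds}. The number of balls in the tree, and the values $E(B')\leq1/r(B')$, are bounded in terms of $\theta_*$, $\theta_0$ and $L$. So by \eqref{flux2} and $C_*\epsilon\leq\frac12$, these balls contribute at most
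\begin{equation}\label{unchargedpart}
C(\theta_*)\,2^{-L}+C(\theta_*,\theta_0,L)\,K^{-1/2}
\end{equation}
to the right side of \eqref{tree}.

Now let $\mathcal{G}_j$ be the family of charged terminal balls with radii in $(2^{-j-1},2^{-j}]$. It is empty unless $j_*\leq j\leq j_1$, where $j_1$ depends only on $\theta_*$, $\theta_0$ and $L$. If a ball of generation $k$ belongs to $\mathcal{G}_j$, then $\epsilon^k\geq2^{-j}$, and so $C_*^k\leq2^{j\eta}$. Summing over the possible $k$, we see that $\mathcal{G}_j$ has overlap at most $C2^{j\eta}$. Hence
\begin{equation*}
\sum_{B'\in\mathcal{G}_j}\int_{B'}e(u)\leq C2^{j\eta}.
\end{equation*}
If $N_j$ is the size of a maximal disjoint subfamily, a comparison of volumes also gives $\#\mathcal{G}_j\leq C2^{j\eta}N_j$. By \eqref{flux1} and H\"older's inequality, the contribution of $\mathcal{G}_j$ to \eqref{tree} is at most
\begin{equation*}
C2^{j\eta}\,2^{-j(2-m/2)}\sum_{B'\in\mathcal{G}_j}\Big(\int_{B'}e(u)\Big)^{m/2}\leq C2^{j(2\eta-2+m/2)}N_j^{1-m/2}.
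\end{equation*}

Suppose that $N_j<2^{jd'}$ for all $j\in[j_*,j_1]$. Since
\begin{equation*}
2\eta-2+\frac m2+d'\Big(1-\frac m2\Big)=2\eta+\frac{d'-3}{2}+\frac{(1-m)(d'-1)}{2}\leq-\eta,
\end{equation*}
the contribution of $\mathcal{G}_j$ is at most $C2^{-j\eta}$. Together with \eqref{unchargedpart}, this gives
\begin{equation*}
\sigma\leq C(\eta)\,2^{-j_*\eta}+C(\theta_*)\,2^{-L}+C(\theta_*,\theta_0,L)\,K^{-1/2}.
\end{equation*}
Choose $j_*$, then $L$, and then $K_2$, so that each term is less than $\sigma/3$ for $K\geq K_2$. These choices do not depend on $u$. With them the last inequality is false, so $N_j\geq2^{jd'}$ for some $j\in[j_*,j_1]$.
\end{proof}

\section{Size of Defects}\label{Size}

Proposition \ref{many} can be iterated with $K$ fixed, because the balls it produces again satisfy its hypothesis. This gives the local form of our result.

\begin{theorem}\label{local}
For every $d\in(2,3)$ there is $m_0=m_0(d,\Lambda)<1$ with the following property. For each $m\in(m_0,1)$ and $\sigma>0$ there is $K_0=K_0(d,\Lambda,m,\sigma)$ such that, if $K\geq K_0$ and $u$ is of class $\mathcal{M}(m,K)$ on a $\sigma$-charged ball $B$, then $B$ contains a compact set $\mathcal{C}$ with $\mathcal{H}^d(\mathcal{C})>0$, at every point $x$ of which:
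\begin{enumerate}
\item[(i)] $\fint_{B_t(x)}s=O(t^{1/2})$ as $t\downarrow0$;
\item[(ii)] the set $\{s>0\}$ has positive measure in every neighborhood of $x$, and the restriction of $n$ to this set has no essential limit at $x$.
\end{enumerate}
\end{theorem}

\begin{proof}
Let $d'=(d+3)/2$ and take $m_0$ from Proposition \ref{many}. We may assume that $\sigma\leq\sigma_m$, so that charged balls are $\sigma$-charged. We may also assume that $r(B)=1$. Choose $j_0\geq1$ so large that
\begin{equation}\label{jzero}
2^{jd'-1}\geq2^{(j+1)d},\qquad2^{2-j(d'-1)}\leq2^{-j-1}\qquad\text{for all }j\geq j_0.
\end{equation}
Let $j_1$ and $K_2$ be given by Proposition \ref{many}. Put $K_0=\max\{K_1,K_2\}$, with $K_1$ from Lemma \ref{shape}.

Let $B'\subset B$ be a $\sigma$-charged ball. Proposition \ref{many} provides $N\geq2^{jd'}$ disjoint charged balls in $\frac34B'$. At least half of them carry energy at most $\frac2N\int_{B'}e(u)$. We call these the successors of $B'$. By \eqref{jzero}, each successor $B''$ satisfies
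\begin{equation}\label{succ}
\#\{\text{successors of }B'\}\geq\Big(\frac{r(B')}{r(B'')}\Big)^d,\qquad E(B'')\leq\frac{r(B'')}{r(B')}E(B'),
\end{equation}
and $2^{-j_1-1}<r(B'')/r(B')\leq\frac12$.

Start from $B$ and take successors indefinitely. Let $\mathcal{C}$ be the set of points that lie in a selected ball of every generation. It is compact, because the closure of each successor lies in its predecessor. Define a probability measure $\mu$ on $\mathcal{C}$ by sharing the mass of each selected ball equally among its successors. By \eqref{succ} and induction, every selected ball $B'$ satisfies
\begin{equation*}
\mu(B')\leq r(B')^d,\qquad E(B')\leq r(B')E(B).
\end{equation*}

In the rest of the proof, constants may depend on $j_1$, $m$ and $E(B)$. Given $t<1$, consider the selected balls of radius at most $t$ whose predecessors have radius greater than $t$. They are disjoint, they cover $\mathcal{C}$, and their radii exceed $2^{-j_1-1}t$. So a ball of radius $t$ meets a bounded number of them, and its $\mu$-measure is at most $Ct^d$. It follows that $\mathcal{H}^d(\mathcal{C})>0$.

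Let $x\in\mathcal{C}$ and let $t$ be small. Let $B'$ be the smallest selected ball that contains $x$ and has radius at least $4t$. Since $x\in\frac34B'$, we have $B_t(x)\subset B'$. Also $r(B')\leq2^{j_1+3}t$. By Lemma \ref{shape},
\begin{equation*}
\fint_{B_t(x)}s\leq C\,a(B')\leq C\,E(B')^{1/2}\leq Ct^{1/2}.
\end{equation*}
This proves (i). Since $x$ lies in arbitrarily small charged balls, (ii) follows from the second statement of Lemma \ref{shape}.
\end{proof}

To obtain the main result, it remains to find one ball that is $\sigma$-charged with $\sigma$ independent of $K$.

\begin{corollary}\label{main}
Let $d\in(2,3)$, $\Lambda\geq1$ and $m\in(m_0(d,\Lambda),1)$. Let $\Omega\subset\R^3$ be a bounded connected smooth domain with outer normal $\nu$, and let $\psi$ be as in Definition \ref{defmin}. Let $u_0:\partial\Omega\to\R^3\setminus\{0\}$ be Lipschitz, with
\begin{equation*}
\Phi_0=\int_{\partial\Omega}|u_0|^{m-1}u_0\cdot\nu\,\mathrm{d}A\neq0.
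\end{equation*}
Then there is $K_0$ such that the following holds for all $K\geq K_0$ and all densities $X$ satisfying \eqref{X} and \eqref{elliptic}. For every minimizer $u$ with boundary values $u_0$, the defect set $\mathcal{Z}(u)$ contains a compact set $\mathcal{C}$ as in Theorem \ref{local}. In particular,
\begin{equation*}
\dim_{\mathcal{H}}\mathcal{Z}(u)\geq d.
\end{equation*}
\end{corollary}

\begin{proof}
We first bound the energy independently of $K$. Extend $J(u_0)$ to a Lipschitz field $G_0$ on $\overline\Omega$. Fix a ball $B_*\Subset\Omega$ and $\beta_*\in C_c^\infty(B_*)$ with integral one. There is $V\in W^{1,4}_0(\Omega;\R^3)$ with $\dv V=\Phi_0\beta_*-\dv G_0$. Put $G=G_0+V$. By \eqref{fromG}, the map $w=|G|^{q-1}G$ is in $H^1$, has trace $u_0$, and satisfies $D(w)=0$ outside $B_*$. Replace it in $B_*$ by the extension of Lemma \ref{extension}. Then $D(w)=0$ in all of $\Omega$. Comparison with $w$ gives
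\begin{equation}\label{global}
\int_\Omega e(u)\leq M,
\end{equation}
where $M$ is independent of $K$, of $X$, and of the minimizer $u$.

The set $\mathcal{A}$ of maps $v$ with trace $u_0$ and $\int_\Omega|\nabla v|^2\leq M$ is compact in $L^2(\Omega)$. Let $\varphi_h=\min\{1,\operatorname{dist}(x,\partial\Omega)/h\}$. For $v\in\mathcal{A}$, the trace theorem and the H\"older continuity of $J$ give
\begin{equation*}
\lim_{h\downarrow0}\int_\Omega J(v)\cdot\nabla\varphi_h=-\Phi_0\neq0.
\end{equation*}
So $J(v)$ is not divergence free in $\Omega$. Hence there is a ball $B\subset\Omega$ of radius at most $1$ such that $F(\frac12B)>0$ for $v$. By the continuity of $F$ and the compactness of $\mathcal{A}$, there are $\sigma_1>0$ and finitely many such balls with this property: each $v\in\mathcal{A}$ has $F(\frac12B)\geq\sigma_1$ for one of them.

In view of \eqref{flux1} and \eqref{global}, every minimizer therefore has a $\sigma$-charged ball of radius at most $1$, where $\sigma>0$ is independent of $K$ and $X$. The minimizer is of class $\mathcal{M}(m,K)$ on this ball by Lemma \ref{exist}, and Theorem \ref{local} applies.
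\end{proof}

\begin{remark}
The flux condition holds for every $m$ if $u_0\cdot\nu>0$. This includes the normal anchoring $n=\nu$, $s=s_0>0$ on any smooth domain. Since $K_0$ is the same for all $X$ satisfying \eqref{elliptic}, for $\Lambda>1$ the conclusion holds on a nonempty open set of constants $(\kappa_1,\dots,\kappa_8)\in\R^8$.
\end{remark}

\begin{remark}
Allowing $s$ to change sign does not affect the result when $\psi$ is even and $s>0$ on $\partial\Omega$. Indeed, replacing $(s,n)$ by $(-s,-n)$ on $\{s<0\}$ preserves the energy and the defect set.
\end{remark}

We close with the case $\kappa_7=\kappa_8=0$, which Corollary \ref{main} does not cover. The proof uses the standard null Lagrangian of the Ericksen model, cf. \cite{LinWang}.

\begin{proposition}\label{plap}
Let $1<p<\infty$, $\alpha=(p-1)/p$ and $\gamma=1/p$. Let $X$ be given by \eqref{X} with
\begin{equation*}
(\kappa_1,\dots,\kappa_8)=(1/\alpha,\,1,\,1/\gamma,\,0,\,\gamma,\,\alpha-\gamma,\,0,\,0).
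\end{equation*}
Then $X$ is positive definite. If $v$ is $p$-harmonic in $\Omega\subset\R^3$, then $u=|\nabla v|^{p-1}\nabla v$ minimizes $\int_BX$ for its own boundary values in every ball $B\Subset\Omega$, and $\mathcal{Z}(u)=\{\nabla v=0\}$.
\end{proposition}

\begin{proof}
Since $\alpha,\gamma<1$, we have $W(n)\geq|\nabla n|^2$, and so $X$ is positive definite. Write $\nabla_\perp s=\nabla s-(\nabla s\cdot n)n$. For any map $u=sn$,
\begin{equation*}
\tr(\nabla u)^2-(\dv u)^2=s^2\left[\tr(\nabla n)^2-(\dv n)^2\right]+2s\nabla s\cdot\left[(\nabla n)n-(\dv n)n\right],
\end{equation*}
and the integral of the left side over $B$ depends only on the trace of $u$. Expanding the squares, we find
\begin{multline*}
X(u)-\left[\tr(\nabla u)^2-(\dv u)^2\right]\\
=\frac1\alpha\left(s\dv n+\alpha\nabla s\cdot n\right)^2+\frac1\gamma\left|s(\nabla n)n-\gamma\nabla_\perp s\right|^2+s^2(n\cdot\curl n)^2.
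\end{multline*}
On $\{s>0\}$, the right side vanishes exactly when $\dv(s^\alpha n)=0$ and $\curl(s^\gamma n)=0$.

For a $p$-harmonic $v$, the gradient is continuous, $v$ is smooth where $\nabla v\neq0$, and $V=|\nabla v|^{(p-2)/2}\nabla v$ is in $H^1_{\mathrm{loc}}$; see \cite{Lindqvist} and the references there. Hence $u=|V|V$ is continuous and in $H^1_{\mathrm{loc}}$. For this map, $s^\gamma n=\nabla v$ and $s^\alpha n=|\nabla v|^{p-2}\nabla v$. So the right side vanishes almost everywhere, and $u$ is minimizing.
\end{proof}

Thus any bound below $3$ for the dimension of the defect sets of nontrivial minimizers with $\kappa_7=\kappa_8=0$ would imply that a nonconstant $p$-harmonic function in a domain of $\R^3$ cannot be constant on an open set. To our knowledge this problem is open for $p\neq2$, cf. \cite{GM}, \cite{Lindqvist}.

\end{document}
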